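\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}

\renewcommand\a{\alpha}
\newcommand\s{\sigma}
\newcommand\la{\lambda}
\newcommand\BA{\mathbf A}
\newcommand\bB{\mathbf B}
\newcommand\BC{\mathbf C}
\newcommand\BF{\mathbf F}
\newcommand\BH{\mathbf H}
\newcommand\BN{\mathbf N}
\newcommand\BQ{\mathbf Q}
\newcommand\BT{\mathbf T}
\newcommand\BU{\mathbf U}
\newcommand\BV{\mathbf V}
\newcommand\BZ{\mathbf Z}
\newcommand\Bk{\mathbf k}
\newcommand\Ba{\mathbf a}
\newcommand\Bi{\mathbf i}
\newcommand\Bj{\mathbf j}
\newcommand\Be{{\boldsymbol\eta}}
\newcommand\SC{\mathscr C}
\newcommand\SE{\mathscr E}
\newcommand\SF{\mathscr F}
\newcommand\SL{\mathscr L}
\newcommand\SU{\mathscr U}
\newcommand\SV{\mathscr V}
\newcommand\iv{^{-1}}
\newcommand\wt{\widetilde}
\newcommand\ul{\underline}
\newcommand\hH{\widehat H}
\newcommand\Pol{\operatorname{Pol}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
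\newcommand\Ext{\operatorname{Ext}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\ch{\operatorname{ch}}
\newcommand\tr{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\def\para#1{\par\medskip\textbf{#1}\addtocounter{thm}{1}}
\def\remark#1{\par\medskip\noindent\textbf{Remark #1}\addtocounter{thm}{1}}

\begin{document}

\title[Diagram automorphisms and KLR algebras]
{Diagram automorphisms and KLR algebras\\ of non-symmetric type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be the Khovanov-Lauda-Rouquier (KLR) algebra of a Cartan datum,
$\s$ an admissible diagram automorphism of prime order $p$, and $\ul R$ the KLR
algebra of the folded datum in characteristic $p$. We prove that $\ul R$ is the
Tate cohomology of $\s$ acting on an idempotent truncation of $R$. The same holds
for Kac-Moody 2-categories and for cyclotomic quotients. We also prove that doubly laced
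KLR algebras are Ext algebras of sheaves on spaces of complex and quaternionic
quiver representations. These results give geometric realizations of the KLR
algebras of all non-symmetric finite and affine types: over any field in the
doubly laced types, in characteristic 3 in the triply laced types, and in
characteristic 2 in type $A_{2n}^{(2)}$. Finally, Tate cohomology is a monoidal
functor, and its Euler characteristic takes the $\s$-stable simple modules of
symmetric type to the dual canonical basis of the folded type.
\end{abstract}

\maketitle

\begin{center}
{\sc Introduction}
\end{center}
\par\medskip

Let $X$ be a Cartan datum, $\BU_q^-$ the negative part of its quantum group, and
$\bB$ the canonical basis of $\BU_q^-$. Khovanov-Lauda [KL1], [KL2] and Rouquier [R1]
defined graded algebras $R(\nu)$, the KLR algebras, whose modules categorify
$\BU_q^-$. For symmetric $X$ these algebras come from geometry.
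Varagnolo-Vasserot [VV] and Rouquier [R2] identified $R(\nu)$ with the Ext algebra of
Lusztig's sheaves on a representation space of a quiver, and deduced that in
characteristic 0 its simple modules give the dual canonical basis.
Maksimau [Ma] extended the identification to positive characteristic.

A non-symmetric datum $\ul X$ arises by folding a symmetric datum $X$ along an admissible
diagram automorphism $\s$, and its quantum group $\ul\BU_q^-$ has two
categorifications. The first is due to Lusztig [L]. It uses sheaves for $X$ with an action of
$\s$, and recovers $\ul\BU_q^-$ and its canonical basis $\ul\bB \simeq \bB^{\s}$ from the
traces of $\s$. Algebraic versions, in terms of the KLR algebra of $X$, were
developed by McNamara [Mc], Ma-Shoji-Zhou [MSZ2] and Wu [Wu].
The second is the KLR algebra $\ul R(\nu)$ of $\ul X$ itself, which is defined by generators and
relations. In general it does not give $\ul\bB$, since Tsuchioka found negative structure
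constants for $\ul\bB$ (see [K2]). As far as we know, no functor between the two
categorifications has been constructed, and $\ul R(\nu)$ has not been realized as an Ext algebra
of sheaves. The closest comparisons known to us are those of Webster [W2], who relates a
deformation of $\ul R(\nu)$ to a symmetric KLR algebra, and of Oh [O], who folds numerical
invariants by means of cluster algebras. In this paper we construct such a functor, and such
realizations.

Our starting point is the algebra $\BV_q$ of Shoji-Zhou [SZ1], [SZ2], studied further in [MSZ1].
For $\s$ of prime order $p$, they take the $\s$-fixed part of the integral form of $\BU_q^-$,
divide it by the sums $x + \s(x) + \cdots + \s^{p-1}(x)$, and obtain $\ul\BU_q^-$ modulo $p$.
We apply the same operation, which is the Tate cohomology $\hH^0$, to the KLR algebra itself.
For a suitable idempotent $e$ and a twisted action of $\s$, we prove that
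\begin{equation*}
\hH^0\bigl(eR(\nu)e\bigr) \simeq \ul R(\nu)
\end{equation*}
as graded algebras in characteristic $p$ (Theorem 2.4). Here $X$ is an arbitrary Cartan datum.
The isomorphism extends to the Kac-Moody 2-categories (Theorem 5.3) and to the cyclotomic
quotients (Theorem 5.5).

In geometric terms, $\ul R(\nu)$ is the Ext algebra of Lusztig's sheaves in his folded category,
provided that the coefficients have characteristic $p$ and the traceless objects are set to zero
in the category itself (Theorem 3.4). When $(\a_i,\a_i) \in \{2,4\}$ for all $i$,
we give a second realization, valid over every field. We place a complex vector space at
each short vertex and a quaternionic one at each long vertex, and show that the resulting
Ext algebra is the KLR algebra (Theorem 3.2). The two constructions together cover all
finite and affine types (Corollary 3.5). We do not obtain a realization in characteristic 0
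for the triply laced types or for $A_{2n}^{(2)}$.

On the level of modules, Tate cohomology is a monoidal functor $\BT = \BT^0 \oplus \BT^1$ from
$\s$-equivariant $R$-lattices over $\BZ_p$ to $\BZ/2$-graded $\ul R$-modules (Theorem 4.2).
Suppose that $X$ is symmetric, and let $M_b$ be a lattice in the simple module attached to
$b \in \bB^{\s}$. We prove that the elements $[\BT^0(M_b)] - [\BT^1(M_b)]$ form the dual
canonical basis for $\ul X$, and that the leading composition factors of the modules
$\BT^0(M_b)$ are precisely the simple $\ul R$-modules (Theorem 4.5). Thus the bases
given by the two categorifications are read off from the same modules.

Several of our tools come from other settings. The functor $\hH^0$ is the Brauer construction
of modular representation theory (see [Th]). Its use in sheaf theory, and for transferring
representations along an automorphism of order $p$, goes back to Treumann [Tr] and
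Treumann-Venkatesh [TV]. Quivers with division algebras at the vertices are the species of
Dlab-Ringel [DR]. Identifying an Ext algebra through its polynomial representation is the method of
[VV] and [R2].

\section{Preliminaries}

\para{1.1.}
Let $X = (I, (\ ,\ ))$ be a Cartan datum with simple roots $\a_i$ $(i \in I)$. Put
$d_i = (\a_i,\a_i)/2$, $a_{ij} = (\a_i,\a_j)/d_i$ and $Q_+ = \sum_i \BN\a_i$.
We call $X$ symmetric if all $d_i = 1$. For $\nu \in Q_+$ of height $n$, let $I^{\nu}$ be the set of
sequences $\Bi = (i_1, \dots, i_n)$ with $\sum_k\a_{i_k} = \nu$, and put
$f_{\Bi} = f_{i_1}\cdots f_{i_n} \in \BU_q^-$.

Put $\BA = \BZ[q,q\iv]$. Let ${}_{\BA}\BU_{\nu}$ be the part of weight $-\nu$ of Lusztig's integral
form, and $\bB_{\nu}$ its canonical basis. The dual basis of
$\Hom_{\BA}({}_{\BA}\BU_{\nu}, \BA)$ is written as $\{b^* \mid b \in \bB_{\nu}\}$. We normalize
Lusztig's non-degenerate form as in [SZ2, 1.4], so that $(f_i,f_i) = (1-q^{2d_i})\iv$.
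By [L, 14.2.3, 14.4.3] we have the following.
\par\medskip\noindent
(1.1.1) \ If $x \in {}_{\BA}\BU_{\nu}$ is bar-invariant and $(x,x) \in 1 + q\BZ[[q]]$, then
$x \in \pm\bB_{\nu}$.

\para{1.2.}
Let $\Bk$ be an integral domain. Fix polynomials $Q_{ij}(u,v) = Q_{ji}(v,u)$ over $\Bk$, with
$Q_{ii} = 0$, and with $Q_{ij} = 1$ if $a_{ij} = 0$. For $i \ne j$ we require that $Q_{ij}$ be
homogeneous of degree $-2(\a_i,\a_j)$, where $\deg u = 2d_i$ and $\deg v = 2d_j$, and that the
coefficient $t_{ij}$ of $u^{-a_{ij}}$ be a unit. For $g \in \Bk[x_1, \dots, x_n]$, put
$\partial_kg = (s_kg - g)/(x_k - x_{k+1})$.

The KLR algebra $R(\nu)$ is generated by orthogonal idempotents $e(\Bi)$ $(\Bi \in I^{\nu})$ with
sum 1, by $x_1, \dots, x_n$, which commute with each other and with the $e(\Bi)$, and by
$\tau_1, \dots, \tau_{n-1}$. The remaining relations are as follows, where $(i,j) = (i_k,i_{k+1})$.
\begin{equation*}
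\tag{1.2.1}
\begin{gathered}
\tau_ke(\Bi) = e(s_k\Bi)\tau_k, \qquad \tau_k\tau_l = \tau_l\tau_k \quad (|k-l| > 1), \\
(\tau_kg - (s_kg)\tau_k)e(\Bi) = \delta_{ij}(\partial_kg)e(\Bi), \qquad
\tau_k^2e(\Bi) = Q_{ij}(x_k,x_{k+1})e(\Bi), \\
(\tau_{k+1}\tau_k\tau_{k+1} - \tau_k\tau_{k+1}\tau_k)e(\Bi) =
\delta_{i,i_{k+2}}\frac{Q_{ij}(x_k,x_{k+1}) - Q_{ij}(x_{k+2},x_{k+1})}{x_k - x_{k+2}}e(\Bi).
\end{gathered}
\end{equation*}
It is graded by $\deg x_ke(\Bi) = 2d_i$ and $\deg\tau_ke(\Bi) = -(\a_i,\a_j)$.

We fix a total order on $I$. The {\it standard parameters} are given, for $i<j$, by
\begin{equation*}
\tag{1.2.2}
Q_{ij}(u,v) = (u^{l/d_i} - v^{l/d_j})^{m_{ij}}, \quad
l = \operatorname{lcm}(d_i,d_j), \quad m_{ij} = -(\a_i,\a_j)/l.
\end{equation*}
A change of the order alters them by signs, which are absorbed by rescaling the $\tau_ke(\Bi)$.
In the non-symmetric finite and affine types, the diagram is a tree and all $m_{ij} \le 1$.
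For these types, over an algebraically closed field, any parameters can be made standard by
rescaling the generators.

\para{1.3.}
For $w \in S_n$, define $\tau_w$ by means of any one reduced expression of $w$. The elements
$\tau_wx^ae(\Bi)$, where $x^a$ runs over the monomials, form a $\Bk$-basis of $R(\nu)$.
Put $P_{ij} = Q_{ij}$ if $i<j$, and $P_{ij} = 1$ if $i>j$. Then $R(\nu)$ acts faithfully on
$\Pol = \bigoplus_{\Bi}\Bk[x_1, \dots, x_n]e(\Bi)$, where $e(\Bi)$ is the projection, $x_k$ is the
multiplication, and
\begin{equation*}
\tag{1.3.1}
\tau_k(ge(\Bi)) = \begin{cases}
(\partial_kg)e(\Bi) &\text{ if } i_k = i_{k+1}, \\
P_{i_ki_{k+1}}(x_{k+1},x_k)(s_kg)e(s_k\Bi) &\text{ if } i_k \ne i_{k+1}.
\end{cases}
\end{equation*}
For these facts see [R1, 3.2] and [KL2].

\para{1.4.}
Assume that $\Bk$ is a field. We recall some results of [KL1], [KL2]. All modules are graded, and
$\dim_q$ denotes the graded dimension. Simple modules are finite dimensional and absolutely
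simple. Each has a unique shift which is self-dual with respect to the anti-involution fixing
the generators. For a finite dimensional module $M$, put $(\ch M)(f_{\Bi}) = \dim_qe(\Bi)M$.
Then $\ch$ identifies the Grothendieck group of such modules with
$\Hom_{\BA}({}_{\BA}\BU_{\nu},\BA)$. Moreover,
\begin{equation*}
\tag{1.4.1}
\dim_qe(\Bi)R(\nu)e(\Bj) = (f_{\Bi},f_{\Bj}).
\end{equation*}

Fix a sequence $j_1, j_2, \dots$ which contains each element of $I$ infinitely often. For a
finitely supported sequence $\Ba = (a_1,a_2,\dots)$ in $\BN$, put
$f^{(\Ba)} = f_{j_1}^{(a_1)}f_{j_2}^{(a_2)}\cdots$. The {\it string} of a non-zero functional
$\chi$ on ${}_{\BA}\BU_{\nu}$ is the lexicographically largest $\Ba$ of weight $\nu$ with
$\chi(f^{(\Ba)}) \ne 0$. The following holds by [KL1, 3.2], [KL2] and [K1, \S5].
\par\medskip\noindent
(1.4.2) \ Let $\chi$ run either over the characters of the self-dual simple modules, or over the
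$b^*$. Then $\chi$ is determined by its string $\Ba$, and $\chi(f^{(\Ba)}) = 1$. The string of
$b^*$ is given in the crystal $\bB$ by $a_1 = \varepsilon_{j_1}(b)$,
$a_2 = \varepsilon_{j_2}(\tilde e_{j_1}^{a_1}b)$, and so on.
\par\medskip
We also use the theorem of [VV] and [R2], in the following form.
\par\medskip\noindent
(1.4.3) \ Let $X$ be symmetric, the parameters standard, and $\Bk$ of characteristic 0. The
self-dual simple modules are $L_b$ $(b \in \bB_{\nu})$, with $\ch L_b = b^*$. The graded
multiplicity of $L_b \otimes L_c^*$ in the bimodule $R(\nu)$ is
$(b,c) \in \delta_{bc} + q\BN[[q]]$.

\para{1.5.}
We view a product of generators ending with $e(\Bi)$ as a diagram of strands coloured by $I$.
A crossing of strands of colours $i,j$ is called {\it essential} if $(\a_i,\a_j) \ne 0$.
This includes the case $i=j$. Let $F_m \subset R(\nu)$ be the span of the products with at most
$m$ essential crossings. For a given $\Bi$, let $\ell_e(w)$ be the number of essential crossings
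in $\tau_we(\Bi)$. It is the number of inversions of $w$ whose two colours are not orthogonal.

\begin{lem}
The elements $\tau_wx^ae(\Bi)$ with $\ell_e(w) \le m$ form a basis of $F_m$. If a product
$\tau_{k_1}\cdots\tau_{k_r}e(\Bi)$ has underlying permutation $w$ and exactly $m = \ell_e(w)$
essential crossings, then it is congruent to $\tau_we(\Bi)$ modulo $F_{m-1}$.
\end{lem}

\begin{proof}
Take a product with $m$ essential crossings. In (1.2.1), the correction term for moving a
polynomial past $\tau_k$, or for a braid move, is non-zero only if the crossings involved are
essential. So both operations can be performed freely modulo $F_{m-1}$. The square of an
inessential crossing is the identity, and a product containing the square of an essential one lies in
$F_{m-1}$. Any word in the $s_k$ is brought to a given reduced word by braid moves and
cancellation of squares. Hence our product is congruent to 0 or to some $\tau_wx^ae(\Bi)$ with
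$\ell_e(w) = m$. The first assertion follows by induction on $m$ and by 1.3. A word for $w$ has at
least $\ell_e(w)$ essential crossings, so no essential square can appear when $m = \ell_e(w)$.
This proves the second assertion.
\end{proof}

\para{1.7.}
Let $\s$ generate a group of prime order $p$. Let $\Bk$ be $\BZ_p$ or a field of characteristic
$p$, and put $\BF = \Bk/p\Bk$. Put $N = 1 + \s + \cdots + \s^{p-1}$. The Tate cohomology of a
$\Bk[\s]$-module $M$ consists of the $\BF$-vector spaces
\begin{equation*}
\hH^0(M) = M^{\s}/NM, \qquad \hH^1(M) = \Ker N/(\s-1)M.
\end{equation*}
The elements of $NM$ are called norms. Both spaces vanish for free modules, and a short exact
sequence gives a periodic long exact sequence. If $\s$ acts on an algebra $C$, and compatibly on a
$C$-module $M$, then $\hH^0(C)$ is an algebra acting on $\hH^0(M)$ and $\hH^1(M)$.
The following is immediate.
\par\medskip\noindent
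(1.7.1) \ If $\s$ permutes a basis of $M$, then the fixed basis elements give a basis of
$\hH^0(M)$. If moreover $\Bk = \BZ_p$, then $\hH^1(M) = 0$.
\par\medskip
Let $M, M'$ be $\BZ_p[\s]$-lattices. We regard $\hH = \hH^0 \oplus \hH^1$ as $\BZ/2$-graded.
Then
\begin{gather*}
\tag{1.7.2}
\dim\hH^0(M) - \dim\hH^1(M) = \tr(\s,M), \\
\tag{1.7.3}
\hH(M) \otimes_{\BF} \hH(M') \simeq \hH(M \otimes M') \quad\text{by the cup product.}
\end{gather*}
In fact, $M$ is a direct sum of copies of $\BZ_p$, $\BZ_p[\s]$ and $\BZ_p[\s]/\BZ_pN$
([CR, \S34]). Both formulas are clear for the first two modules, and follow for the third from
the long exact sequence.

\section{The algebra $\BV(\nu)$}

\para{2.1.}
Let $X$ be any Cartan datum. Let $\s$ be a permutation of $I$ of prime order $p$ which preserves
$(\ ,\ )$ and is admissible, that is, $(\a_i,\a_j) = 0$ for distinct $i,j$ in one orbit.
Let $\ul I$ be the set of orbits. The folded Cartan datum $\ul X$ has the simple roots
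$\a_{\eta} = \sum_{i \in \eta}\a_i$ $(\eta \in \ul I)$, with the restricted form. Objects attached
to $\ul X$ are underlined. Thus $\ul Q_+ = Q_+^{\s}$. We order $I$ so that the orbits are
intervals, and this orders $\ul I$.

Let $\Bk, \BF$ be as in 1.7, and assume that $Q_{\s(i)\s(j)} = Q_{ij}$. Then the $P_{ij}$ are also
$\s$-invariant. For $\eta,\eta' \in \ul I$, let $\s$ permute the variables $u_i$ $(i \in \eta)$
and $v_j$ $(j \in \eta')$. By (1.7.1), $\hH^0(\Bk[u_i,v_j]) = \BF[y,y']$, where $y = \prod u_i$ and
$y' = \prod v_j$. For $\eta \ne \eta'$ we define
\begin{equation*}
\tag{2.1.1}
\ul Q_{\eta\eta'}(y,y') = \text{ the class of } \prod_{i \in \eta,\, j \in \eta'}Q_{ij}(u_i,v_j).
\end{equation*}
This polynomial has degree $-2(\a_{\eta},\a_{\eta'})$. By setting $v_j = 0$, we see that
$\ul t_{\eta\eta'} = \prod_{i,j} t_{ij}$ is a unit. So (2.1.1) is a system of parameters for $\ul X$.
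Let $\ul R(\nu)$ be the corresponding KLR algebra over $\BF$.

Such classes are computed as follows. Assume that $|\eta| = p$, and take $i \in \eta$,
$j \in \eta'$ and $g \in \BZ[u,v]$. Then
\begin{equation*}
\tag{2.1.2}
\prod_{r=0}^{p-1}g(u_{\s^r(i)},v_{\s^r(j)}) \quad\text{has the class}\quad g(y, y'^{\,p/|\eta'|}).
\end{equation*}
Indeed, the product expands into a sum over the maps from $\BZ/p$ to the set of terms of $g$.
The non-constant maps form free orbits and contribute a norm. The constant maps give
the stated class, since $c^p \equiv c \pmod p$ for $c \in \BZ$.

\para{2.2.}
Fix $\nu \in Q_+^{\s}$. Let $\s_0$ be the automorphism of $R(\nu)$ which sends $e(\Bi)$ to
$e(\s\Bi)$ and fixes all $x_k,\tau_k$. For $\Be = (\eta_1, \eta_2, \dots) \in \ul I^{\nu}$, let
$\wt\Be \in I^{\nu}$ be obtained by writing out each orbit in increasing order. We index the
places of $\wt\Be$ by
\begin{equation*}
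\Omega(\Be) = \{(k,i) \mid i \in \eta_k\},
\end{equation*}
and call $\{k\} \times \eta_k$ the $k$-th block. The blocks are the orbits of the action
$\s(k,i) = (k,\s(i))$. Put $e_{\Be} = e(\wt\Be)$ and $e = \sum_{\Be}e_{\Be}$.

The sequences $\s\wt\Be$ and $\wt\Be$ differ by a reordering inside the blocks. Let
$u_{\Be} \in e_{\Be}R(\nu)e(\s\wt\Be)$ be the product of inessential crossings which performs this
reordering, and $u_{\Be}\iv$ the reversed product. We define
\begin{equation*}
\tag{2.2.1}
\s(z) = u_{\Be'}\s_0(z)u_{\Be}\iv \qquad (z \in e_{\Be'}R(\nu)e_{\Be}).
\end{equation*}
Let $\s$ act on $e_{\Be}\Pol = \Bk[x_{k,i}]$ by $x_{k,i} \mapsto x_{k,\s(i)}$. By (1.3.1), an
inessential crossing merely renames the variables. It follows that $\s(z)$ acts on $e\Pol$ as
$\s \circ z \circ \s\iv$, and that
\begin{equation*}
\tag{2.2.2}
u_{\Be}\s_0(u_{\Be})\cdots\s_0^{p-1}(u_{\Be}) = e_{\Be}.
\end{equation*}
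Hence (2.2.1) is an automorphism of $eR(\nu)e$ with $\s^p = 1$. We define a graded $\BF$-algebra by
\begin{equation*}
\BV(\nu) = \hH^0\bigl(eR(\nu)e\bigr).
\end{equation*}

\para{2.3.}
Put $Y_ke_{\Be} = \prod_{i \in \eta_k}x_{k,i}\,e_{\Be}$. Put $T_ke_{\Be} = \tau_we_{\Be}$, where $w$
interchanges the blocks $k$ and $k+1$ and keeps the order inside each. Write
$(\eta,\eta') = (\eta_k,\eta_{k+1})$. These two elements have degrees $(\a_{\eta},\a_{\eta})$ and
$-(\a_{\eta},\a_{\eta'})$. By (1.3.1), $T_k$ acts on $e_{\Be}\Pol$ as follows.
\par\medskip\noindent
(2.3.1) \ If $\eta = \eta'$, it is the product over $i \in \eta$ of the operators $\partial$ in the
variables $x_{k,i}, x_{k+1,i}$. If $\eta \ne \eta'$, it interchanges the two blocks and then
multiplies by $\prod_{i \in \eta,\, j \in \eta'}P_{ij}(x_{k+1,i},x_{k,j})$.
\par\medskip\noindent
These operators commute with $\s$. Since $\Pol$ is faithful, $e_{\Be}, Y_k, T_k$ are $\s$-fixed,
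and so they define elements of $\BV(\nu)$.

\begin{thm}
There exists an isomorphism of graded $\BF$-algebras $\ul R(\nu) \simeq \BV(\nu)$ such that
$e(\Be) \mapsto e_{\Be}$, $x_k \mapsto Y_k$ and $\tau_k \mapsto T_k$.
\end{thm}

\remark{2.5.}
The twist in (2.2.1) is necessary. If $\nu$ involves an orbit of size $p$, then $\s_0$ permutes
the $e(\Bi)$ freely, and the Tate cohomology of $R(\nu)$ for $\s_0$ is zero.
The simplest instance of the theorem is the folding of $A_3$ to $B_2$. For $\eta = \{1,3\}$ and
$\eta' = \{2\}$, the double crossing is, up to sign,
$(u_1 - v)(u_3 - v) = y + v^2 - N(u_1v)$. This is the quadratic relation of type $B_2$ modulo 2.
\par\medskip
We prove the theorem by bounding $\BV(\nu)$ from above and from below.

\begin{lem}
We have $\dim_q\BV(\nu) \le \dim_q\ul R(\nu)$ coefficientwise. If $\Bk = \BZ_p$, the graded trace
of $\s$ on $e_{\Be'}R(\nu)e_{\Be}$ is equal to $\dim_qe(\Be')\ul R(\nu)e(\Be)$.
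\end{lem}

\begin{proof}
The space $e_{\Be'}R(\nu)e_{\Be}$ has the basis $\tau_wx^ae_{\Be}$, where $w$ runs over the colour
preserving bijections $\Omega(\Be) \to \Omega(\Be')$. Two places with non-orthogonal colours lie in
different blocks. So whether $w$ inverts them depends only on the blocks which contain them and
their images. Hence $\ell_e(\s w\s\iv) = \ell_e(w)$.

Since $u_{\Be}$ has no essential crossings, $\s$ preserves the filtration $F_m$.
The element $\s(\tau_we_{\Be})$ is a product of crossings with underlying permutation $\s w\s\iv$,
and exactly $m = \ell_e(w)$ of them are essential. By Lemma 1.6,
\begin{equation*}
\s(\tau_wx^ae_{\Be}) \equiv \tau_{\s w\s\iv}\,\s(x^a)e_{\Be} \mod F_{m-1}.
\end{equation*}
Thus $\s$ permutes a basis of the associated graded module. A pair $(w,x^a)$ is fixed if and only
if $w$ sends blocks to blocks and $x^a$ is a monomial in the $Y_k$. These pairs correspond
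bijectively to the basis of $e(\Be')\ul R(\nu)e(\Be)$ given in 1.3, and the degrees agree by 2.3.
This proves the assertion on the trace. The inequality follows from (1.7.1), since
$\dim\hH^0$ is subadditive in short exact sequences.
\end{proof}

\begin{lem}
The $\BV(\nu)$-module $\hH^0(e\Pol)$ is the polynomial representation $\ul\Pol$ of $\ul R(\nu)$,
with $e_{\Be}, Y_k, T_k$ acting as $e(\Be), x_k, \tau_k$.
\end{lem}

\begin{proof}
By (1.7.1), $\hH^0(e_{\Be}\Pol) = \BF[y_1,y_2,\dots]$ with $y_k = \prod_ix_{k,i}$. The assertion is
clear for $e_{\Be}$ and $Y_k$. For $T_k$ with $\eta_k \ne \eta_{k+1}$, it follows from (2.3.1) and
(2.1.1). Assume that $\eta_k = \eta_{k+1} = \eta$. There is nothing to prove if $|\eta| = 1$, so
let $|\eta| = p$. The operator $T_k$ commutes with $y_l$ for $l \ne k,k+1$. Put
$g(u,v) = (u^bv^a - u^av^b)/(u-v)$. By (2.3.1),
\begin{equation*}
T_k(y_k^ay_{k+1}^b) = \prod_{i \in \eta}g(x_{k,i},x_{k+1,i}).
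\end{equation*}
By (2.1.2), the class of this product is $g(y_k,y_{k+1}) = \partial_k(y_k^ay_{k+1}^b)$.
\end{proof}

\para{2.8.}
Let $\BV'$ be the subalgebra of $\BV(\nu)$ generated by the $e_{\Be}, Y_k, T_k$. Since $\ul R(\nu)$
acts faithfully on $\ul\Pol$, Lemma 2.7 gives a graded surjection $\BV' \to \ul R(\nu)$.
By Lemma 2.6, it is bijective and $\BV' = \BV(\nu)$. This proves Theorem 2.4.

The next lemma shows which KLR algebras are obtained in this way.

\begin{lem}
\begin{enumerate}
\item[(i)] If the $Q_{ij}$ are standard, then so are the $\ul Q_{\eta\eta'}$.
\item[(ii)] Let $Y$ be a Cartan datum such that $p$ divides some $d_i$, and let $J$ be the set of
vertices at which $d_i$ has the largest $p$-adic valuation. Then $Y = \ul X$ for some $(X,\s)$, where
each $i \in J$ is replaced by $p$ vertices with the number $d_i/p$, and the other vertices are
unchanged.
\end{enumerate}
\end{lem}

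\begin{proof}
(i) Take $\eta<\eta'$, and let $l$ be as in (1.2.2) for $i \in \eta$, $j \in \eta'$.
If $|\eta| = |\eta'| = 1$, nothing changes. Otherwise, by (2.1.2), the orbit of the pair $(i,j)$
contributes $(y^{pl/d_{\eta}} - y'^{\,pl/d_{\eta'}})^{m_{ij}}$ to (2.1.1). The number
$\ul l = \operatorname{lcm}(d_{\eta},d_{\eta'})$ is $l$ or $pl$. In both cases this factor is a power of
$y^{\ul l/d_{\eta}} - y'^{\,\ul l/d_{\eta'}}$ in characteristic $p$. The total exponent is determined
by the degree.

(ii) For $i,j \in J$, $k \notin J$ and $r,s \in \BZ/p$, put
$(\a_{i,r},\a_{j,s}) = \delta_{rs}(\a_i,\a_j)/p$ and $(\a_{i,r},\a_k) = (\a_i,\a_k)/p$.
The last number is divisible by $d_i/p$. It is also divisible by $d_k$, since $d_k$ has a smaller
$p$-adic valuation than $d_i$. So we obtain a Cartan datum $X$, and we put $\s(i,r) = (i,r+1)$.
\end{proof}

\section{Geometric realization}

\para{3.1.}
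Assume that $d_i \in \{1,2\}$ for all $i \in I$. Let $\Bk$ be any field, and take the standard
parameters. Put $D_i = \BC$ if $d_i = 1$, and let $D_i$ be the algebra $\BH \supset \BC$ of
quaternions if $d_i = 2$. For $\nu = \sum\nu_i\a_i$, let $W_i = D_i^{\nu_i}$, a right vector space
over $D_i$. Put
\begin{equation*}
E = \bigoplus_{i<j}\Hom_{D_i \cap D_j}(W_i,W_j)^{\oplus m_{ij}}, \qquad G = \prod_iGL_{D_i}(W_i).
\end{equation*}
Thus the connected real Lie group $G$ acts on the real vector space $E$.

For $\Bi \in I^{\nu}$, let $\SF_{\Bi}$ be the compact manifold of flags
$0 = W^0 \subset \cdots \subset W^n = \bigoplus_iW_i$, where each $W^k$ is a sum of $D_i$-subspaces
of the $W_i$, and $\mathsf L_k = W^k/W^{k-1}$ is a $D_{i_k}$-line at the vertex $i_k$. Put
\begin{equation*}
\wt\SF_{\Bi} = \{(W^{\bullet},z) \in \SF_{\Bi} \times E \mid z(W^k) \subset W^{k-1} \text{ for all } k\}.
\end{equation*}
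This is a vector bundle over $\SF_{\Bi}$. It is simply connected, hence orientable, and its real
dimension is an even number $2n_{\Bi}$. The projection $\pi_{\Bi} : \wt\SF_{\Bi} \to E$ is proper.
In the equivariant derived category $D_G(E;\Bk)$ of [BL], put
$\SL_{\Bi} = (\pi_{\Bi})_*\Bk[n_{\Bi}]$. If $X$ is symmetric, these are Lusztig's sheaves, and the
next theorem is that of [VV], [R2], [Ma].

\begin{thm}
Assume that all $d_i \in \{1,2\}$. Over any field $\Bk$, there exists an isomorphism of graded
algebras
\begin{equation*}
R(\nu) \simeq \bigoplus_{\Bi,\Bj \in I^{\nu}}\Ext_G^{\bullet}(\SL_{\Bi},\SL_{\Bj}).
\end{equation*}
\end{thm}

\begin{proof}
Denote the right hand side by $\SE$. First we show that
\begin{equation*}
\tag{3.2.1}
\dim_q\SE \le \dim_qR(\nu).
\end{equation*}
Put $Z = \wt\SF_{\Bi} \times_E \wt\SF_{\Bj}$. By proper base change and Poincar\'e duality, as in
[CG, 8.6], $\Ext^m_G(\SL_{\Bi},\SL_{\Bj})$ is the equivariant Borel-Moore homology
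$H^G_{n_{\Bi}+n_{\Bj}-m}(Z)$. By the Bruhat decomposition over $D_i$, the $G$-orbits on
$\SF_{\Bi} \times \SF_{\Bj}$ are indexed by the $w \in S_n$ with $w\Bi = \Bj$. The part $Z_w$ of $Z$
over such an orbit is a vector bundle. The stabilizer of a point of the orbit retracts to the product
$M$ of the groups of unit vectors in $D_{i_1}, \dots, D_{i_n}$, each of which is $U(1)$ or $Sp(1)$.
Hence $Z_w$ is equivariantly orientable, and
\begin{equation*}
H_G^{\bullet}(Z_w) = H^{\bullet}(BM) = \Bk[x_1, \dots, x_n].
\end{equation*}
Here $x_k = c_1(\mathsf L_k)$ if $D_{i_k} = \BC$, and $x_k = -c_2(\mathsf L_k)$ if $D_{i_k} = \BH$,
so that $\deg x_k = 2d_{i_k}$. By Poincar\'e duality, the homology of $Z_w$ is a free module of rank one
over this ring, whose generator has the Ext degree $n_{\Bi} + n_{\Bj} - \dim Z_w$.

We compute this degree as a sum over the pairs of strands of $w$. A pair with the same colour $i$
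contributes $2d_i$ to $n_{\Bi} + n_{\Bj}$. It contributes $2d_i$ to $\dim Z_w$ if it is not
inverted, and $4d_i$ if it is. Next take a pair with colours $i<j$. The space of linear maps between
the two lines has real dimension $2\max(d_i,d_j)$, so the $m_{ij}$ arrows together give the dimension
$h = -2(\a_i,\a_j)$. If the pair is not inverted, it contributes equally to $n_{\Bi}+n_{\Bj}$ and
to $\dim Z_w$. If it is inverted, these maps are allowed by exactly one of the two flags, and the
contributions are $h/2$ and 0. Therefore
\begin{equation*}
n_{\Bi} + n_{\Bj} - \dim Z_w = \deg\tau_we(\Bi).
\end{equation*}
Now (3.2.1) follows from 1.3 and the long exact sequences in Borel-Moore homology.

The algebra $\SE$ acts on $\bigoplus_{\Bi}H_G^{\bullet}(\wt\SF_{\Bi}) = \Pol$. Next we show the
following.
\par\medskip\noindent
(3.2.2) \ Each generator of $R(\nu)$ acts on $\Pol$ as an element of $\SE$ of the same degree.
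\par\medskip\noindent
This is clear for $e(\Bi)$ and $x_k$. For $\tau_k$ we use pull-backs and Gysin maps along proper
$G$-maps of oriented manifolds over $E$. These are induced by morphisms in $D_G(E;\Bk)$.
Put $(i,j) = (i_k,i_{k+1})$.

Assume that $i=j$. As there are no loops, $z(W^{k+1}) \subset W^{k-1}$ on $\wt\SF_{\Bi}$.
So forgetting $W^k$ is a fibre bundle over a manifold mapping to $E$, and its fibre is the projective
line over $D_i$, a sphere of dimension $2d_i$. Consider the Gysin map followed by the pull-back.
It has degree $-2d_i$ and is linear over the $s_k$-invariant polynomials. It kills 1, and it sends
$x_k$ to $\pm1$, since $x_k$ generates the top integral cohomology of the fibre.
Hence it is $\pm\partial_k$.

Assume that $i \ne j$. Then $\SF_{\Bi} = \SF_{s_k\Bi}$. Restrict from $\wt\SF_{\Bi}$ to the subbundle
$\wt\SF_{\Bi} \cap \wt\SF_{s_k\Bi}$, and apply the Gysin map into $\wt\SF_{s_k\Bi}$. This element of
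$\SE$ has degree $h/2 = -(\a_i,\a_j)$. The normal bundle of the second inclusion is 0 if $i>j$, and
is $\Hom(\mathsf L_k,\mathsf L_{k+1})^{\oplus m_{ij}}$ if $i<j$. We compute its Euler class over
$\BZ$ on a maximal torus of $M$. A quaternionic line has weights $\pm t$, and its class $x$ is $t^2$.
If $t,t'$ are weights of the two lines, the Euler class of $\Hom(\mathsf L_k,\mathsf L_{k+1})$ is
$\pm(t-t')$ when both lines are complex, and $\pm(t-t')(t+t')$ in the other three cases. So it is
always
\begin{equation*}
\pm\bigl(x_k^{l/d_i} - x_{k+1}^{l/d_j}\bigr), \qquad l = \max(d_i,d_j).
\end{equation*}
After the lines are renumbered for $s_k\Bi$, our operator is (1.3.1) up to sign. This proves (3.2.2).

Since $R(\nu)$ acts faithfully on $\Pol$, (3.2.2) gives a graded surjection from a subalgebra of
$\SE$ onto $R(\nu)$. By (3.2.1), this subalgebra is $\SE$ and the map is bijective.
\end{proof}

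\para{3.3.}
Keep the assumptions of 3.1. Let $\s$ be as in 2.1, let $\Bk$ have characteristic $p$, and let
$\nu \in Q_+^{\s}$. The identity maps $W_i \to W_{\s(i)}$ give an action of $\s$ on $E$ and $G$.
Following [L, Chapters 11, 12], consider the category of pairs $(A,\phi)$, where
$A \in D_G(E;\Bk)$ and $\phi : \s^*A \simeq A$ has the identity as its $p$-fold composite.
Morphisms are required to commute with $\phi$. A pair is traceless if it is of the form
$\bigoplus_{r=0}^{p-1}\s^{*r}A'$, with $\phi$ the cyclic permutation. Let $\SC$ be the quotient of this
category by the morphisms which factor through traceless pairs.

The manifold $\wt\SF_{\wt\Be}$ does not depend on the order inside the blocks. So $\s$ acts on it, and
$\SL_{\wt\Be}$ becomes an object $\SL_{\Be}$ of $\SC$.

\begin{thm}
There exists an isomorphism of graded algebras
\begin{equation*}
\ul R(\nu) \simeq \bigoplus_{\Be,\Be' \in \ul I^{\nu}}\ \bigoplus_{m \in \BZ}
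\Hom_{\SC}(\SL_{\Be},\SL_{\Be'}[m]),
\end{equation*}
where $\ul R(\nu)$ has the standard parameters.
\end{thm}

\begin{proof}
The morphisms of pairs are the $\s$-fixed morphisms in $D_G(E;\Bk)$. The identity of a traceless
pair is a norm, and a norm with source $A$ factors through $\bigoplus_r\s^{*r}A$. Hence the right hand
side is $\hH^0(e\SE e)$. On $H_G^{\bullet}(\wt\SF_{\wt\Be})$, $\s$ permutes the classes $x_{k,i}$ as in
2.2. Since $\Pol$ is faithful, the action of $\s$ on $e\SE e = eR(\nu)e$ is therefore (2.2.1).
Now apply Theorem 2.4 and Lemma 2.9 (i).
\end{proof}

By Lemma 2.9 (ii) we obtain the following.

\begin{cor}
Let $Y$ be a Cartan datum, and consider its KLR algebra with the standard parameters over a field
$\Bk$. It is realized by Theorem 3.2 if all $d_i \in \{1,2\}$. It is realized by Theorem 3.2 or
Theorem 3.4 if $\Bk$ has characteristic $p$ and all $d_i \in \{1,2,p,2p\}$. In particular, we have
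a geometric realization
\begin{enumerate}
\item[(i)] over any field, for $B_n$, $C_n$, $F_4$, $B_n^{(1)}$, $C_n^{(1)}$, $F_4^{(1)}$,
$A_{2n-1}^{(2)}$, $D_{n+1}^{(2)}$, $E_6^{(2)}$,
\item[(ii)] in characteristic $3$, for $G_2$, $G_2^{(1)}$, $D_4^{(3)}$,
\item[(iii)] in characteristic $2$, for $A_{2n}^{(2)}$.
\end{enumerate}
\end{cor}

\remark{3.6.}
By applying Theorem 2.4 repeatedly, one reaches in characteristic $p$ every datum whose $d_i$ are of
the form $p^a$ or $2p^a$. On the other hand, a construction like that of Theorem 3.2, with
$R(\a_i) = H_G^{\bullet}(\mathrm{pt})$ over every field, cannot exist for $d_i = 3$. No space has the
mod 2 cohomology $\BF_2[x]$ with $\deg x = 6$, because $Sq^6 = Sq^2Sq^4 + Sq^5Sq^1$ would force
$x^2 = 0$.

\section{Tate cohomology and canonical bases}

\para{4.1.}
We return to the setting of 2.1, with $\Bk = \BZ_p$. Let $\nu \in Q_+^{\s}$. An {\it equivariant
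lattice} is a graded $R(\nu)$-module $M$, free of finite rank over $\BZ_p$, together with a graded
$\BZ_p$-linear automorphism $\s_0$ such that $\s_0^p = 1$ and $\s_0(zm) = \s_0(z)\s_0(m)$.
Let $\s$ act on $e_{\Be}M$ as $u_{\Be}\s_0$. Then $\s^p = 1$ by (2.2.2), and this action is compatible
with (2.2.1). By Theorem 2.4,
\begin{equation*}
\BT^s(M) = \hH^s(eM) \qquad (s = 0,1)
\end{equation*}
are graded $\ul R(\nu)$-modules over $\BF_p$. Put $\BT = \BT^0 \oplus \BT^1$ and
$\chi_M = \ch\BT^0(M) - \ch\BT^1(M)$. By (1.7.2), the values of $\chi_M$ are graded traces,
\begin{equation*}
\tag{4.1.1}
\chi_M(\ul f_{\Be}) = \tr_q(\s,e_{\Be}M).
\end{equation*}
For equivariant lattices $M, M'$ of weights $\nu,\nu' \in Q_+^{\s}$, let $M \circ M'$ be the
$R(\nu+\nu')$-module induced from $M \otimes M'$. It is again an equivariant lattice.

\begin{thm}
There exists a natural isomorphism $\BT(M) \circ \BT(M') \simeq \BT(M \circ M')$ of
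$\ul R(\nu+\nu')$-modules, which preserves both gradings and is compatible with associativity.
\end{thm}

\begin{proof}
The inclusion $eM \otimes eM' \subset e(M \circ M')$ commutes with $\s$. Together with the cup product,
it gives an $\ul R(\nu) \otimes \ul R(\nu')$-linear map $\BT(M) \otimes \BT(M') \to \BT(M \circ M')$.
This induces the required homomorphism, which is natural and associative. We show that it is
bijective.

Fix $\Be \in \ul I^{\nu+\nu'}$. For a subset $S \subset \Omega(\Be)$ of weight $\nu$, let $\Bi_S$ and
$\Bj_S$ be the subsequences of $\wt\Be$ on $S$ and on its complement. Let $w_S$ be the shuffle which
carries the first $|S|$ places to $S$. By 1.3,
\begin{equation*}
e_{\Be}(M \circ M') = \bigoplus_SC_S, \qquad
C_S = \tau_{w_S} \otimes e(\Bi_S)M \otimes e(\Bj_S)M'.
\end{equation*}
By Lemma 1.6, the sum of the $C_S$ with $\ell_e(w_S) \le m$ is $e_{\Be}F_m(M \otimes M')$, which is
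$\s$-stable. As in the proof of Lemma 2.6, $\ell_e(w_{\s S}) = \ell_e(w_S)$. The permutation underlying
$u_{\Be}\s_0(\tau_{w_S})$ is $w_{\s S}w'$, where $w'$ preserves the set of the first $|S|$ places.
Hence, by Lemma 1.6, $\s$ maps $C_S$ to $C_{\s S}$ in the associated graded module.

If $\s S = S$, then $S$ is a union of blocks, and we choose $\tau_{w_S}$ to be a product of the $T_k$.
Then $C_S$ is itself $\s$-stable, and is isomorphic to $e(\Bi_S)M \otimes e(\Bj_S)M'$ as a
$\BZ_p[\s]$-module. Let $C$ be the sum of these $C_S$. The quotient $e_{\Be}(M \circ M')/C$ is filtered by
free $\BZ_p[\s]$-modules, so $\hH(C) = e(\Be)\BT(M \circ M')$. By (1.7.3) and the shuffle decomposition
for $\ul R$, our homomorphism maps $e(\Be)(\BT(M) \circ \BT(M'))$ isomorphically onto $\hH(C)$.
\end{proof}

\para{4.3.}
Now assume that $X$ is symmetric, with the standard parameters. Let $L_b$ be the simple modules over
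$\BQ_p$ given in (1.4.3). We define strings for $\ul X$ by a sequence $\xi_1,\xi_2,\dots$ in $\ul I$,
and strings for $X$ by the sequence obtained from it by writing out each orbit. For
$\Ba = (a_1,a_2,\dots)$, put $\Be(\Ba) = (\xi_1^{a_1},\xi_2^{a_2},\dots)$, and let $\wt\Ba$ be obtained
by repeating each $a_k$ exactly $|\xi_k|$ times. The sequence $\wt{\Be(\Ba)}$ differs from the word of
$f^{(\wt\Ba)}$ by inessential crossings.

Take $b \in \bB_{\nu}^{\s}$. The numbers $\varepsilon_i(b)$ are constant on an orbit $\xi$. The crystal
operators for distinct $i,j \in \xi$ commute, and $\tilde e_i$ does not change $\varepsilon_j$. So
$\prod_{i \in \xi}\tilde e_i^{\,\varepsilon_i(b)}b$ is again $\s$-fixed (cf. [SZ2, 2.9]). It follows that the
string of $b^*$ is $\wt{\Ba_b}$ for some $\Ba_b = (a_1,a_2,\dots)$. Put $\Be_b = \Be(\Ba_b)$.
By (1.4.2), $\Ba_b$ determines $b$, and
\begin{equation*}
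\tag{4.3.1}
\dim_qe_{\Be_b}L_b = \prod_k\bigl([a_k]_q^!\bigr)^{|\xi_k|}, \qquad
e_{\Be(\Ba)}L_b = 0 \quad\text{for } \Ba > \Ba_b.
\end{equation*}

\begin{lem}
Let $b \in \bB_{\nu}^{\s}$. There exists a unique graded automorphism $\s_0$ of $L_b$, compatible with
$\s_0$ on $R(\nu)$, such that
\begin{equation*}
\tag{4.4.1}
\tr_q(\s,e_{\Be_b}L_b) = \prod_k[a_k]^!_{q^{|\xi_k|}}.
\end{equation*}
It satisfies $\s_0^p = 1$, and all the traces $\tr_q(\s,e_{\Be}L_b)$ are bar-invariant. For any
$\s_0$-stable graded $R(\nu)$-lattice $M \subset L_b$, $\s$ permutes a homogeneous basis of
$e_{\Be_b}M$.
\end{lem}

\begin{proof}
The twist of $L_b$ by $\s_0$ has the character $b^*$. Hence a compatible automorphism exists, and it is
unique up to a scalar. The algebra $e_{\Be_b}R(\nu)e_{\Be_b}$ contains
$H = \bigotimes_k\bigotimes_{i \in \xi_k}R(a_k\a_i)$, and $\s$ permutes the tensor factors. The nil
Hecke algebra $R(a\a_i)$ is a matrix algebra of size $a!$ over the symmetric polynomials. So by (4.3.1)
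the $H$-module $e_{\Be_b}L_b$ is, up to a shift, the tensor product of the coinvariant algebras of the
groups $S_{a_k}$, one for each pair $(k,i)$. For the same reason $e_{\Be_b}M$ is this tensor product
over $\BZ_p$. By Schur's lemma, $\s$ acts on it as a scalar multiple of the permutation of the factors.
The condition (4.4.1) says precisely that this scalar is 1. This gives the existence, the uniqueness and
the last assertion. Moreover, $\s_0^p$ is a scalar on $L_b$, and it is 1 by (2.2.2).

The anti-involution in 1.4 commutes with $\s_0$ and sends $u_{\Be}$ to $u_{\Be}\iv$. So the
contragredient of $\s_0$ is a compatible automorphism of the dual module, which is again $L_b$, and
its traces are the bar conjugates of $\tr_q(\s\iv,e_{\Be}L_b) = \tr_q(\s,e_{\Be}L_b)$. It satisfies
(4.4.1), and the bar-invariance follows from the uniqueness.
\end{proof}

For each $b \in \bB_{\nu}^{\s}$, choose any $\s_0$-stable graded lattice $M_b \subset L_b$. For example, one can
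take the $R(\nu)$-module over $\BZ_p$ generated by the orbit of a non-zero homogeneous vector.

\begin{thm}
Assume that $X$ is symmetric, and let $\nu \in Q_+^{\s}$.
\begin{enumerate}
\item[(i)] The module $\BT^0(M_b)$ has exactly one composition factor $\ul L_b$ with the string $\Ba_b$.
All other composition factors of $\BT^0(M_b)$ and $\BT^1(M_b)$ have smaller strings. The map
$b \mapsto \ul L_b$ is a bijection from $\bB_{\nu}^{\s}$ onto the set of self-dual simple
$\ul R(\nu)$-modules over $\BF_p$.
\item[(ii)] There exists a bijection $\bB_{\nu}^{\s} \simeq \ul\bB_{\nu}$, $b \mapsto \ul b$, such that
\begin{equation*}
\ch\BT^0(M_b) - \ch\BT^1(M_b) = \ul b^*.
\end{equation*}
\end{enumerate}
\end{thm}

\begin{proof}
By (4.3.1), $e(\Be(\Ba))\BT(M_b) = 0$ for $\Ba > \Ba_b$. By Lemma 4.4 and (1.7.1),
$e(\Be_b)\BT^1(M_b) = 0$, and the graded dimension of $e(\Be_b)\BT^0(M_b)$ is the right hand side of
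(4.4.1). In view of (1.4.2), this proves the first two assertions of (i). It also shows that $\ul L_b$
is self-dual and that $b \mapsto \ul L_b$ is injective. Put $\chi_b = \chi_{M_b}$. Then $\chi_b$ has the
string $\Ba_b$, and
\begin{equation*}
\tag{4.5.1}
\chi_b(\ul f^{(\Ba_b)}) = 1.
\end{equation*}

Next we show that there exist $C_{bc} \in \delta_{bc} + q\BZ[[q]]$ such that
\begin{equation*}
\tag{4.5.2}
(\ul f_{\Be},\ul f_{\Be'}) = \sum_{b,c \in \bB_{\nu}^{\s}}\chi_b(\ul f_{\Be})\,C_{bc}\,\chi_c(\ul f_{\Be'})
\qquad (\Be,\Be' \in \ul I^{\nu}).
\end{equation*}
By (1.4.1) and Lemma 2.6, the left hand side is $\tr_q(\s,e_{\Be}R(\nu)e_{\Be'})$. Extend the scalars to
$\BQ_p$, and filter $R(\nu)$ by the powers of its graded radical. This filtration is $\s_0$-stable, and
it is finite in each degree. The associated graded bimodule is
$\bigoplus_{b,c \in \bB_{\nu}}L_b \otimes L_c^* \otimes K_{bc}$, where
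$\dim_qK_{bc} \in \delta_{bc} + q\BN[[q]]$ by (1.4.3). The summands are permuted by $\s_0$, and only those
with $b,c \in \bB^{\s}$ contribute to the trace. On such a summand, $\s_0$ is the tensor product of the
automorphism of $L_b$, the contragredient automorphism of $L_c^*$, and an automorphism of $K_{bc}$ of
order dividing $p$. Let $C_{bc}$ be the graded trace of the last one. Its coefficients are integers by
(1.7.2). The degree zero part of $K_{bb}$ comes from the quotient $\End(L_b)$ of $R(\nu)$, and so the
action on it is trivial. Now (4.5.2) follows from (4.1.1) and the bar-invariance in Lemma 4.4.

Since the form on $\ul\BU_q^-$ is non-degenerate, (4.5.2) shows that $|\bB_{\nu}^{\s}|$ is at least the
rank of ${}_{\BA}\ul\BU_{\nu}$. This rank is the number of self-dual simple $\ul R(\nu)$-modules. Hence
$b \mapsto \ul L_b$ is surjective, and (i) is proved.

By (i), the $\chi_b$ are unitriangular with respect to the $\ch\ul L_b$. So they form an $\BA$-basis of
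$\Hom_{\BA}({}_{\BA}\ul\BU_{\nu},\BA)$. Let $\{\ul b\} \subset {}_{\BA}\ul\BU_{\nu}$ be the dual basis.
It is bar-invariant, because the $\ul f_{\Be}$ span the weight space over $\BQ(q)$ and have
bar-invariant coordinates. By (4.5.2), $(\ul b,\ul c) = C_{bc}$. Thus $\ul b \in \pm\ul\bB_{\nu}$ by
(1.1.1). The sign is $+$ by (4.5.1) and (1.4.2). This proves (ii).
\end{proof}

\remark{4.6.}
The bijection $b \mapsto \ul b$ preserves strings, so it is the one of [L, 14.4.9]. The description of
$\ul b^*$ by traces of $\s$ is essentially contained in [L] and [Mc]. What is new in Theorem 4.5 is that
these traces are Euler characteristics of modules over $\ul R(\nu)$, and that these modules contain all
the simple $\ul R(\nu)$-modules. For example, (i) gives the coefficientwise bound
\begin{equation*}
\dim_qe(\Be)\ul L_b \le b^*(f_{\wt\Be})
\end{equation*}
for the simple characters of non-symmetric type in characteristic $p$. Since the trace of $\s$ is
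congruent to the dimension modulo $p$, (ii) also gives
$\ul b^*(\ul f_{\Be}) \equiv b^*(f_{\wt\Be}) \pmod p$. This congruence is the correspondence of
[SZ2, Theorem 3.18].

\section{2-categories and cyclotomic quotients}

\para{5.1.}
In this section $X$ is arbitrary, $\s$ and $Q_{ij}$ are as in 2.1, and $\Bk$ is a field of
characteristic $p$. Let $P$ be a weight lattice with a compatible action of $\s$, in which the $\a_i$
are linearly independent. Let $h_i$ be the simple coroots. We use $P^{\s}$ as the weight lattice of $\ul X$, with
$\langle h_{\eta},\la\rangle = \langle h_i,\la\rangle$ for $i \in \eta$. Only the weights in
$P^{\s} + \sum_i\BZ\a_i$ will occur. In each coset of the root lattice choose a $\s$-fixed weight $\la$ and
put $c_{i,\la} = 1$. Extend this by $c_{i,\la+\a_j} = t_{ij}c_{i,\la}$, where $t_{ii} = 1$. Then
$c_{\s(i),\s\la} = c_{i,\la}$.

Let $\SU$ be the Kac-Moody 2-category of [KL3], [R1], in the cyclic form of [BHLW] with the bubble
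parameters $c_{i,\la}$. Its 1-morphisms are the words in $E_i,F_i$ applied to $1_{\la}$, and we take the
2-morphisms of all degrees together. They are linear combinations of planar diagrams of oriented,
$I$-coloured strands with dots. The defining relations are of four kinds.
\begin{enumerate}
\item[(a)] Invariance under planar isotopy.
\item[(b)] The relations (1.2.1) for upward strands, numbered from the right.
\item[(c)] For $i \ne j$, the two sideways crossings between $E_iF_j$ and $F_jE_i$ are mutually inverse.
\item[(d)] The bubble relations and the extended $\mathfrak{sl}_2$ relations. These involve a single
colour $i$, depend only on $\langle h_i,\la\rangle$ and $c_{i,\la}$, and have coefficients in
$\BZ[c_{i,\la}^{\pm1}]$.
\end{enumerate}

Fix two 1-morphisms. For each matching $w$ of the boundary points which respects colours and
orientations, choose a diagram $D_w$ with the minimal number of crossings. Consider the elements
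$D_wx^a\beta$, where $x^a$ places dots at one end of each strand, and $\beta$ is a monomial in the bubbles
of positive degree in the rightmost region. For each colour only one orientation of bubbles is used,
determined by the sign of $\langle h_i,\la\rangle$. These elements span the space of 2-morphisms by
[KL3, 3.2], and they form a basis by the non-degeneracy theorem of Webster [W1], [W2].

\para{5.2.}
For $\eta \in \ul I$, let $E_{\eta}$ be the product of the $E_i$ $(i \in \eta)$, and $F_{\eta}$ the
product of the $F_i$ in the opposite order. Take two words in $E_{\eta},F_{\eta}$ applied to $1_{\la}$,
with $\la \in P^{\s}$. As in (2.2.1), $\s$ acts on the 2-morphisms between them, by recolouring and then
reordering each block of boundary points by inessential crossings. This action is compatible with both
compositions. By applying $\hH^0$ to these spaces, we obtain a 2-category $\SV$ with the set of objects
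$P^{\s}$.

Let $\ul\SU$ be the Kac-Moody 2-category of $\ul X$, with the parameters (2.1.1) and
$\ul c_{\eta,\la} = \prod_{i \in \eta}c_{i,\la}$. The {\it cable} of a diagram in $\ul\SU$ is obtained by
replacing each strand of colour $\eta$ by parallel strands of the colours $i \in \eta$, and each dot by a
dot on every one of them.

\begin{thm}
Cabling gives an isomorphism of graded 2-categories $\ul\SU \simeq \SV$.
\end{thm}

\begin{proof}
The cables of dots and upward crossings are $\s$-fixed by 2.3. So are those of cups and caps, since
the reorderings at the two ends slide along the cable and cancel. We check the relations of $\ul\SU$.
The relations (a) and (c) follow from the same relations in $\SU$, and (b) follows from Theorem 2.4.

For (d) we may assume that $|\eta| = p$. Take distinct $i,j \in \eta$. Since $Q_{ij} = 1$, the relations
(a), (b), (c) show that a strand of colour $j$ passes through the dots, crossings, cups and caps of colour
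$i$ without correction terms. It changes neither $\langle h_i,\la\rangle$ nor $c_{i,\la}$. Let $H$ be a
space of 2-morphisms of the 2-category with one colour and these two constants. Superposing $p$ diagrams,
one in each colour of $\eta$, is then a well-defined linear map from $H^{\otimes p}$ to $\SU$. It is
compatible with compositions, and it carries the cyclic permutation of the factors to $\s$. For $z \in H$,
let $\theta(z) \in \SV$ be the class of the image of $z^{\otimes p}$. As in (2.1.2), $\theta$ is additive and
$\theta(cz) = c^p\theta(z)$. Moreover $\theta$ preserves both compositions, and it sends each generator to its
cable. Hence it turns the relations (d) for $i$ into the relations (d) for $\eta$, with
$c_{i,\la}^p = \ul c_{\eta,\la}$. Thus cabling is a 2-functor.

It remains to show that it is bijective on 2-morphisms. Filter a space of 2-morphisms of $\SU$ by the
number of essential crossings. The reduction of a diagram to the elements $D_wx^a\beta$ in [KL3, 3.2]
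uses dot slides, triple moves, bubble slides, and the removal of curls and bigons. None of them increases
the number of essential crossings. The correction terms of dot slides and triple moves have fewer
essential crossings, and an inessential bigon is removed without correction. So Lemma 1.6 holds for the
basis $\{D_wx^a\beta\}$, with the same proof. Hence $\s$ preserves the filtration, and
$\s(D_wx^a\beta)$ is congruent to $D_{\s(w)}\s(x^a)\s(\beta)$ modulo lower terms.

A $\s$-fixed matching $w$ joins blocks to blocks, and for it we choose $D_w$ to be the cable of a minimal
diagram. Then $\s$ permutes the elements $D_wx^a\beta$ exactly. In each free orbit of matchings choose one
$w$, and replace the basis elements belonging to this orbit by the $\s^r(D_wx^a\beta)$. By triangularity we
obtain a basis, and it is permuted by $\s$. Its fixed elements are precisely the cables of the basis
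elements for $\ul\SU$. The theorem now follows from (1.7.1).
\end{proof}

\para{5.4.}
Let $\Lambda \in P^{\s}$ be dominant. The cyclotomic quotient $R^{\Lambda}(\nu)$ is the quotient of $R(\nu)$
by the ideal generated by the $x_1^{\langle h_{i_1},\Lambda\rangle}e(\Bi)$. Let $\SC(\Lambda)$ be the quotient
of the category $\SU1_{-\Lambda}$ by the $\SU$-stable ideal generated by the identities of the
$F_i1_{-\Lambda}$ and by the endomorphisms of $1_{-\Lambda}$ of positive degree. By [KK], [R2], [W1], the
morphisms in $\SC(\Lambda)$ between the words of weight $\nu$ in the $E_i$ form the algebra
$R^{\Lambda}(\nu)$.

\begin{thm}
For $\nu \in Q_+^{\s}$, the isomorphism of Theorem 2.4 induces an isomorphism
$\ul R^{\Lambda}(\nu) \simeq \hH^0\bigl(eR^{\Lambda}(\nu)e\bigr)$.
\end{thm}

\begin{proof}
Apply $\hH^0$ to the morphisms in $\SC(\Lambda)$ between the words in $E_{\eta},F_{\eta}$. We obtain a
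category $\SC'$, on which $\ul\SU$ acts by Theorem 5.3. In $\SC'$ we have $F_{\eta}1_{-\Lambda} = 0$ and
$\End(1_{-\Lambda}) = \Bk$. Hence cabling induces a functor $\Psi : \ul\SC(\Lambda) \to \SC'$ which commutes
with the action of $\ul\SU$. It is enough to show that $\Psi$ is fully faithful. We use the usual argument
for minimal categorifications (cf. [R1]).

By adjunction, we only need to treat $\Hom(1_{-\Lambda},Z1_{-\Lambda})$ for a word $Z$ of weight 0. By (c) and
(d), $F_{\eta}E_{\eta'}1_{\la}$ and $E_{\eta'}F_{\eta}1_{\la}$ become isomorphic after shifted copies of $1_{\la}$
are added to one of them. The functor $\Psi$ is bijective on morphisms into a direct sum if and only if
it is so for each summand. Thus, by induction on the length of $Z$, we may move all the $F_{\eta}$ in $Z$ to
the right. Then either $Z1_{-\Lambda} = 0$ in both categories, or $Z$ is empty and both spaces are $\Bk$.
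The theorem follows.
\end{proof}

\end{document}
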